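# The join of aperiodic monoids and groups is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf A$ and $\mathbf G$ be the pseudovarieties of finite aperiodic monoids and of finite groups. We prove that membership in $\mathbf A\vee\mathbf G$ is decidable, and that it is coNP-complete. For every pseudovariety of groups $\mathbf H$, we give a basis of pseudoidentities for $\mathbf A\vee\mathbf H$ and reduce its pointlike problem to that of $\mathbf H$. In particular, separation and covering are decidable for Boolean combinations of star-free languages and group languages.

## 1. Introduction

By the Krohn–Rhodes theorem, every finite monoid divides an iterated wreath product of aperiodic monoids and groups. The monoids that divide a *direct* product of an aperiodic monoid and a group form the join $\mathbf A\vee\mathbf G$. They recognize exactly the Boolean combinations of star-free languages and group languages.

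Whether membership in $\mathbf A\vee\mathbf G$ is decidable is an old problem, usually attributed to Schützenberger and Rhodes. Fountain, Gomes and Gould [9] call it a "celebrated question".

### Previous results

The best results known to us restrict either the input or one of the two factors.

* McAlister characterized the orthodox, and then the regular, semigroups in $\mathbf A\vee\mathbf G$. Steinberg extended these results beyond the regular case, and Fountain, Gomes and Gould treated classes of weakly abundant semigroups. See [9] for an account.
* Steinberg [16] showed that $\mathbf A\vee\mathbf W$ is decidable when $\mathbf W$ is locally finite with computable free objects.
* The smaller join $\mathbf J\vee\mathbf G$ is decidable, by Almeida, Azevedo and Zeitoun [3] and Steinberg [16]. So is $\mathbf R\vee\mathbf G$, by Almeida, Costa and Zeitoun [4]. Here $\mathbf J$ and $\mathbf R$ consist of the $\mathcal J$-trivial and the $\mathcal R$-trivial monoids.

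On the negative side, Auinger and Steinberg [7] constructed a decidable pseudovariety of groups $\mathbf U$ such that $\mathbf A\vee\mathbf U$ is undecidable.

### New results

**Theorem A.** *Membership in $\mathbf A\vee\mathbf G$ is decidable. For monoids given by their multiplication tables, it is coNP-complete.*

**Theorem B.** *For every pseudovariety of groups $\mathbf H$, the join $\mathbf A\vee\mathbf H$ is defined by*
$$(xy^{\omega+1}z)^\omega=(xy^\omega z)^\omega \tag{$*$}$$
*together with those pseudoidentities*
$$x_0\,y_1^{\omega+1}x_1\cdots y_m^{\omega+1}x_m=x_0\,y_1^{\omega}x_1\cdots y_m^{\omega}x_m \tag{$**$}$$
*that hold in $\mathbf H$, where the $x_i,y_i$ are profinite words. For $\mathbf H=\mathbf G$, it suffices to use $\kappa$-terms $x_i,y_i$ such that $x_0y_1x_1\cdots y_mx_m=x_0x_1\cdots x_m$ in the free group.*

A $\kappa$-term is built from words by multiplication and the operation $x\mapsto x^{\omega-1}$. In the free group, this operation is read as inversion.

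**Theorem C.** *There is an algorithm that, given a finite monoid $M$ and $\mathbf s\in M^k$, produces a finite list of $k$-tuples of regular languages with the following property. For every pseudovariety of groups $\mathbf H$, the tuple $\mathbf s$ is $(\mathbf A\vee\mathbf H)$-pointlike if and only if some tuple in the list is $\mathbf H$-inseparable.*

*Hence, if $\mathbf H$ has decidable pointlike sets, so does $\mathbf A\vee\mathbf H$. If separation is decidable for $\mathbf H$, then separation and membership are decidable for $\mathbf A\vee\mathbf H$.*

Pointlike sets are decidable for $\mathbf G$ [6], for $p$-groups [17], for nilpotent groups [1], and for every decidable pseudovariety of abelian groups [8]. So Theorem C applies to all of these. By [7], decidable membership in $\mathbf H$ would not be a sufficient hypothesis.

Theorem A also holds for semigroups. Indeed, a semigroup divides the product of an aperiodic semigroup and a group if and only if adjoining an identity to it gives a monoid in $\mathbf A\vee\mathbf G$.

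### Method

Our first step can be phrased in terms of Uramoto's duality between profinite monoids and semi-galois categories [18]. The duality presents membership as a descent problem for automata, and it presents a pseudovariety of groups as a Galois category. Descent to $\mathbf A\vee\mathbf H$ then becomes descent to $\mathbf A$ after base change along a Galois object (Section 3). This step can also be phrased in classical profinite terms, and it is close to Steinberg's approach to joins [16].

The difficulty is that there are infinitely many Galois objects, with no evident bound on the size of the one required. In Section 4 we use Henckell's theorem to show that one finite set of data describes the obstructions to descent after *every* base change. Sections 5 and 6 derive the basis and the complexity.

## 2. Preliminaries

Let $\Sigma$ be a finite alphabet, and let $\Pi$ be the free profinite monoid on $\Sigma$. Morphisms from $\Sigma^*$ to finite monoids are extended continuously to $\Pi$. We write $u=_{\mathbf V}v$ when the pseudovariety $\mathbf V$ satisfies $u=v$. As usual, $x^\omega$ is the idempotent power of $x$. Tuples are multiplied coordinatewise.

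### Pointlike sets

Let $\varphi:\Sigma^*\to M$ be a surjective morphism onto a finite monoid. A nonempty set $X\subseteq M$ is **$\mathbf V$-pointlike** if there are $u_x\in\Pi$, for $x\in X$, that satisfy $\varphi(u_x)=x$ and are all equal over $\mathbf V$. This does not depend on $\varphi$. A tuple is $\mathbf V$-pointlike if its set of entries is.

We use the following standard facts [2, 14].

* $M\in\mathbf V$ if and only if every $\mathbf V$-pointlike pair has equal entries.
* Products of $\mathbf V$-pointlike sets, or tuples, are $\mathbf V$-pointlike.
* Under a surjective morphism $N\to M$, the $\mathbf V$-pointlike subsets of $M$ are exactly the images of those of $N$.

Regular languages $K_1,\dots,K_k$ are **$\mathbf V$-inseparable** if $\bigcap_i\alpha(K_i)\ne\emptyset$ for every morphism $\alpha$ into a member of $\mathbf V$. Equivalently, by compactness, there are $u_i\in\overline{K_i}\subseteq\Pi$ that are all equal over $\mathbf V$.

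Deciding this property is the *covering problem*, and for $k=2$ it is the *separation problem*. If $\varphi$ recognizes all the $K_i$, they are $\mathbf V$-inseparable exactly when $\prod_i\varphi(K_i)$ contains a $\mathbf V$-pointlike tuple [2].

From now on, **pointlike** without a prefix means $\mathbf A$-pointlike.

For a nonempty subset $Z$ of a finite monoid $N$, let $Z^+$ be the subsemigroup it generates. Let $Z^\infty$ be the ideal of $Z^+$ generated by the idempotents of $Z^+$. Then
$$Z^\infty=\bigcup_{j\ge n}Z^j\qquad\text{for every } n>|N|.$$
Indeed, a product of more than $|N|$ elements has two equal nonempty prefixes. It therefore has the form $xyz$ with $xy=x$, and so equals $xy^\omega z$. Conversely, an idempotent factor can be repeated arbitrarily often.

It follows that, for every morphism $\rho$,
$$ZZ^\infty=Z^\infty Z=Z^\infty Z^\infty=Z^\infty,\qquad \rho(Z^\infty)=\rho(Z)^\infty. \tag{1}$$
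Also, $X^\infty=X$ whenever $X^2=X$. The set $Z^\infty$ is denoted $Z^{\omega+*}$ in [11].

### Three published theorems

**Henckell's theorem** ([10]; see [11, §2]). *The pointlike subsets of a finite monoid form the smallest family of nonempty subsets that contains the singletons and is closed under nonempty subsets, products and $Z\mapsto Z^\infty$.* In particular, they are computable.

**Group separation** (Ash [6] for decidability; Place and Zeitoun [13] for the complexity). *Whether two nondeterministic automata accept $\mathbf G$-inseparable languages is decidable in polynomial time, with the alphabet part of the input.*

**The Ribes–Zalesskii theorem** [15]. *A product of finitely many finitely generated subgroups of a free group $F$ is closed in the profinite topology.*

We use the last theorem in the following form.

> **(RZ)** Let $C,C'\subseteq F$ be disjoint sets, each a finite product of singletons and finitely generated subgroups. Then $C$ and $C'$ have disjoint images in some finite quotient of $F$.

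This holds because $C^{-1}C'$ is a translate of a product of finitely generated subgroups and does not contain $1$.

## 3. Descent and Galois covers

We recall the relevant part of [18, §§3–5]. Consider finite deterministic $\Sigma$-automata, without initial or final states. Those with transition monoid in $\mathbf V$ form a semi-galois category $\mathcal D_{\mathbf V}$, whose fibre functor sends an automaton to its state set.

The endomorphism monoid $\Pi_{\mathbf V}$ of this functor is the free pro-$\mathbf V$ monoid on $\Sigma$, and $\mathcal D_{\mathbf V}$ is the category of finite continuous $\Pi_{\mathbf V}$-sets. Thus an automaton belongs to $\mathcal D_{\mathbf V}$ exactly when its $\Pi$-action descends along $\Pi\to\Pi_{\mathbf V}$. For the Cayley automaton of $M$, the nontrivial $\mathbf V$-pointlike sets are the obstructions to descent.

Let $\mathbf H$ be a pseudovariety of groups. Then $\mathcal D_{\mathbf H}$ is a Galois category. Its Galois objects are the Cayley automata of the surjections $\gamma:\Sigma^*\to G$ with $G\in\mathbf H$, and $\Pi_{\mathbf H}$ is the inverse limit of these groups.

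Every object of $\mathcal D_{\mathbf A\vee\mathbf H}$ is covered by subquotients of products of an object of $\mathcal D_{\mathbf A}$ and an object of $\mathcal D_{\mathbf H}$. So an endomorphism of its fibre functor is determined by its restrictions to these two subcategories. In other words,
$$u=_{\mathbf A\vee\mathbf H}v\iff u=_{\mathbf A}v\ \text{ and }\ \gamma(u)=\gamma(v)\text{ for all }\gamma:\Sigma^*\twoheadrightarrow G\in\mathbf H. \tag{2}$$

Fix a surjection $\varphi:\Sigma^*\to M$ onto a finite monoid. For a surjection $\gamma$ onto a finite group $G$, define the **cover**
$$M_\gamma=\{(\varphi(w),\gamma(w)):w\in\Sigma^*\}\subseteq M\times G,$$
and let $\rho:M_\gamma\to M$ be the projection. As an automaton, $M_\gamma$ is the subobject of $M\times G$ rooted at $(1,1)$. In $M_\gamma$ we have
$$(s,g)^\omega=(s^\omega,1),\qquad (s,g)^{\omega+1}=(s^{\omega+1},g). \tag{3}$$
In particular, each idempotent $e\in M$ has exactly one idempotent lift, namely $\tilde e=(e,1)$.

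**Proposition 1.** *A tuple $\mathbf s\in M^k$ is $(\mathbf A\vee\mathbf H)$-pointlike if and only if, for every $\gamma:\Sigma^*\twoheadrightarrow G\in\mathbf H$, there is $g\in G$ such that $((s_1,g),\dots,(s_k,g))$ is a pointlike tuple of $M_\gamma$.*

*Proof.* Let $C_\gamma\subseteq\Pi^k$ be the closed set of tuples $(u_i)$ such that $\varphi(u_i)=s_i$, the $u_i$ are all equal over $\mathbf A$, and the $\gamma(u_i)$ are all equal. By (2), the first condition says that $\bigcap_\gamma C_\gamma\neq\emptyset$. The second says that each $C_\gamma$ is nonempty. Any finitely many $\gamma$ factor through a single one, so the two conditions are equivalent by compactness. ∎

## 4. Pointlike tuples in all covers at once

### 4.1 Blocks

Let $N$ be a finite monoid, and let $D\subseteq N$ be a pointlike set consisting of idempotents. Put
$$W_N(D)=\{z\in DND:\ D\cup\{z\}\text{ is pointlike}\}.$$
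This set contains $D$. Its elements are tested one at a time, but they turn out to be jointly pointlike.

**Lemma 2.** *The set $W_N(D)$ is pointlike.*

*Proof.* List its elements as $z_1,\dots,z_n$. The product
$$(D\cup\{z_1\})\cdots(D\cup\{z_n\})$$
is pointlike. For each $j$ there are $e,f\in D$ with $ez_j=z_j=z_jf$. Hence the product contains $e^{j-1}z_jf^{n-j}=z_j$. ∎

Fix $k\geq1$. A tuple in $N^k$ is a **block** if all its entries lie in one set $W_N(D)$. Blocks are pointlike by Lemma 2. We obtain them as follows.

> **(B)** Let $Z$ be pointlike, and let $\mathbf e,\mathbf y,\mathbf f\in(Z^+)^k$ with $\mathbf e,\mathbf f$ idempotent. Then $\mathbf e\mathbf y\mathbf f$ is a block.

To see this, let $D$ be the set of idempotents of $Z^+$. The entries of $\mathbf{eyf}$ lie in $DND$, and the pointlike set $Z^\infty$ contains both these entries and $D$.

In particular, if $\mathbf y$ is any pointlike tuple, then $\mathbf y^{\omega+1}=\mathbf y^\omega\mathbf y\mathbf y^\omega$ is a block.

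**Lemma 3.** *Every pointlike tuple in $N^k$ is a product of blocks and constant tuples $(x,\dots,x)$.*

*Proof.* Let $S\subseteq N^k$ be the submonoid generated by blocks and constant tuples. Let $\mathcal F$ be the family of pointlike sets $Z$ such that every $k$-tuple with entries in $Z$ lies in $S$. This family contains the singletons and is closed under nonempty subsets and products. By Henckell's theorem, it suffices to show that $Z\in\mathcal F$ implies $Z^\infty\in\mathcal F$.

Let $\mathbf z$ have entries in $Z^\infty$, and put $r=|N|^k$. Since $Z^\infty=Z^rZ^\infty Z^r$, we can write
$$\mathbf z=\mathbf x_1\cdots\mathbf x_r\;\mathbf y\;\mathbf x'_1\cdots\mathbf x'_r,$$
where $\mathbf y$ has entries in $Z^\infty$ and the other factors have entries in $Z$.

Two of the $r+1$ prefix products coincide, say $\mathbf x_1\cdots\mathbf x_i=\mathbf x_1\cdots\mathbf x_j$ with $0\le i<j\le r$. So the idempotent $\mathbf e=(\mathbf x_{i+1}\cdots\mathbf x_j)^\omega$ fixes $\mathbf x_1\cdots\mathbf x_i$ on the right. Symmetrically, an idempotent $\mathbf f$ with entries in $Z^+$ fixes some suffix $\mathbf x'_{l+1}\cdots\mathbf x'_r$ on the left. Therefore
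$$\mathbf z=\mathbf x_1\cdots\mathbf x_i\,\bigl(\mathbf e\,\mathbf x_{i+1}\cdots\mathbf x_r\,\mathbf y\,\mathbf x'_1\cdots\mathbf x'_l\,\mathbf f\bigr)\,\mathbf x'_{l+1}\cdots\mathbf x'_r.$$
The bracket is a block by (B). The remaining factors lie in $S$ because $Z\in\mathcal F$. ∎

### 4.2 One automaton for the blocks of all covers

Define a nondeterministic automaton $\mathcal A$, depending only on $\varphi$, as follows. Its states are the pairs $(s,T)$ with $s\in M$ and $T\subseteq M$ pointlike. Its initial state is $(1,\{1\})$. Its transitions are:

* $(s,T)\xrightarrow{\,a\,}(s\varphi(a),T\varphi(a))$, for each $a\in\Sigma$;
* $(s,T)\xrightarrow{\,\varepsilon\,}(se,TX)$, for each pointlike $X\subseteq M$ with $X^2=X$ and each idempotent $e\in X$.

Let $R(s,T)\subseteq\Sigma^*$ be the set of labels of paths from the initial state to a state $(s,T')$ with $T'\supseteq T$. These regular languages are computable from $\varphi$.

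**Lemma 4.** *Let $\gamma:\Sigma^*\twoheadrightarrow G$ be any surjection onto a finite group. For $s\in M$, $g\in G$ and $T\subseteq M$, the following are equivalent:*

1. *$g\in\gamma(R(s,T))$;*
2. *some pointlike set $Z\subseteq M_\gamma$ satisfies $(s,g)\in Z$ and $T\subseteq\rho(Z)$.*

*Proof.* Let $Q$ be the submonoid of $M_\gamma\times2^M$ generated by the pairs
$$\bigl((\varphi(a),\gamma(a)),\{\varphi(a)\}\bigr)\qquad\text{and}\qquad(\tilde e,X),$$
with $a,e,X$ as in the definition of $\mathcal A$.

Call $(z,T)$ *generated* if $(z,T')\in Q$ for some $T'\supseteq T$. Call it *realized* if some pointlike $Z$ satisfies $z\in Z$ and $T\subseteq\rho(Z)$. For $z=(s,g)$, these are conditions 1 and 2 respectively. Both properties are preserved by products and by shrinking $T$.

*Generated pairs are realized.* It is enough to check the identity and the generators of $Q$. The identity and the letter generators are realized by singletons. For $(\tilde e,X)$, choose a pointlike $Z\subseteq M_\gamma$ with $\rho(Z)=X$. The pointlike set $Z^\infty$ contains $\tilde e$ by (3), and $\rho(Z^\infty)=X^\infty=X$.

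*Realized pairs are generated.* Let $\mathcal F$ be the family of pointlike $Z\subseteq M_\gamma$ such that $(z,\rho(Z))$ is generated for every $z\in Z$. It contains the singletons, since the letters generate $M_\gamma$. It is also closed under nonempty subsets and products.

Let $Z\in\mathcal F$ and $z\in Z^\infty$. Write
$$z=z_1\cdots z_i\,\tilde e\,z_{i+1}\cdots z_n,$$
with $z_j\in Z$ and $\tilde e$ an idempotent of $Z^+$. Put $X=\rho(Z^\infty)=\rho(Z)^\infty$. Then $X$ is pointlike, $X^2=X$ and $e\in X$, so $(\tilde e,X)\in Q$. By (1),
$$(z,X)=(z_1,\rho(Z))\cdots(z_i,\rho(Z))\,(\tilde e,X)\,(z_{i+1},\rho(Z))\cdots(z_n,\rho(Z)).$$
This is a product of generated pairs, so $Z^\infty\in\mathcal F$. By Henckell's theorem, $\mathcal F$ contains every pointlike set. ∎

**Lemma 5.** *The pointlike sets of idempotents of $M_\gamma$ are the sets $\tilde D=D\times\{1\}$, where $D$ is a pointlike set of idempotents of $M$. Moreover,*
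$$W_{M_\gamma}(\tilde D)=\{(s,g):\ s\in W_M(D),\ g\in\gamma(R(s,D))\}. \tag{4}$$

*Proof.* Let $D$ be a set of idempotents of $M$. If $Z\subseteq M_\gamma$ is pointlike and $D\subseteq\rho(Z)$, then $\tilde D\subseteq Z^\infty$ by (3). Since pointlike sets lift and project along $\rho$, the first assertion follows.

If $z=(s,g)$ lies in the left side of (4), projecting gives $s\in W_M(D)$. Lemma 4, applied with $Z=\tilde D\cup\{z\}$, gives $g\in\gamma(R(s,D))$.

Conversely, let $z=(s,g)$ lie in the right side. Lemma 4 gives a pointlike $Z\ni z$ with $D\subseteq\rho(Z)$, so $\tilde D\subseteq Z^\infty$. Since $s\in DMD$, we have $z=\tilde ez\tilde f$ for some $e,f\in D$. Hence $z$ lies in $\tilde DM_\gamma\tilde D$ and in $Z^\infty$. Thus $\tilde D\cup\{z\}$ is pointlike. ∎

### 4.3 Bounding the number of blocks

A **$k$-pattern** is a sequence of fewer than $2|M|^k$ items. Each item has a value in $M^k$ and $k$ associated languages. There are two kinds of item:

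* a letter $a\in\Sigma$, with value $(\varphi(a),\dots,\varphi(a))$ and all languages equal to $\{a\}$;
* a pair $(D,\mathbf t)$, where $D\subseteq M$ is a pointlike set of idempotents and $t_1,\dots,t_k\in W_M(D)$. Its value is $\mathbf t$, and its $i$th language is $R(t_i,D)$.

The **value** of a pattern $P$ is the product of the values of its items. The language $K_i(P)$ is the concatenation of their $i$th languages. There are finitely many $k$-patterns, and all these data are computable.

**Theorem 6.** *Let $\gamma:\Sigma^*\twoheadrightarrow G$ be any surjection onto a finite group. Then $((s_1,g_1),\dots,(s_k,g_k))$ is a pointlike tuple of $M_\gamma$ if and only if there is a $k$-pattern $P$ of value $\mathbf s$ such that $g_i\in\gamma(K_i(P))$ for all $i$.*

*Proof.* By a *letter tuple* we mean a constant tuple whose entry is $(\varphi(a),\gamma(a))$ for some $a\in\Sigma$. By Lemma 5, a pattern as in the statement exists exactly when the given tuple is a product of fewer than $2|M|^k$ letter tuples and blocks of $M_\gamma$. Such a product is pointlike by Lemma 2.

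Conversely, by Lemma 3, a pointlike tuple is a product $\mathbf z_1\cdots\mathbf z_m$ of letter tuples and blocks. Choose $m$ minimal, and put
$$\mathbf c_i=\rho(\mathbf z_1\cdots\mathbf z_i)\in M^k\qquad(0\le i\le m).$$
Suppose that $\mathbf c_i=\mathbf c_j$ with $j\ge i+2$. The tuple $\mathbf y=\mathbf z_{i+1}\cdots\mathbf z_j$ is pointlike, so $\mathbf y^{\omega+1}$ is a single block by (B).

Replacing $\mathbf y$ by $\mathbf y^{\omega+1}$ does not change the product. The $G$-coordinates are unchanged by (3). The $M$-coordinates are unchanged because $\mathbf c_i\rho(\mathbf y)=\mathbf c_i$. This contradicts the minimality of $m$.

So each element of $M^k$ occurs at most twice among $\mathbf c_0,\dots,\mathbf c_m$. Hence $m<2|M|^k$. ∎

**Corollary 7.** *A tuple $\mathbf s\in M^k$ is $(\mathbf A\vee\mathbf H)$-pointlike if and only if $K_1(P),\dots,K_k(P)$ are $\mathbf H$-inseparable for some $k$-pattern $P$ of value $\mathbf s$.*

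*Proof.* By Proposition 1 and Theorem 6, the first condition is equivalent to the following: for every $\gamma:\Sigma^*\twoheadrightarrow G\in\mathbf H$, some pattern $P$ of value $\mathbf s$ satisfies $\bigcap_i\gamma(K_i(P))\ne\emptyset$.

If this holds, one pattern works for all $\gamma$. Otherwise, choose for each of the finitely many patterns a morphism $\gamma_P$ for which it fails. The product of the $\gamma_P$ has image in $\mathbf H$, and every pattern fails for it. The converse is immediate. ∎

**Proof of Theorem C.** Take $\Sigma=M$, with $\varphi$ the evaluation map, and list the tuples $(K_1(P),\dots,K_k(P))$ for the patterns of value $\mathbf s$. Corollary 7 gives the required property. The remaining assertions follow from the facts recalled in Section 2. Separation and membership need only $k=2$. ∎

## 5. Membership and pseudoidentities

The pseudoidentity $(*)$ holds in $\mathbf A$ and in $\mathbf G$, and hence in every $\mathbf A\vee\mathbf H$. In its presence the blocks take a simple form. Write $H_e$ for the maximal subgroup at an idempotent $e$.

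**Lemma 8.** *Let $N$ be a finite monoid satisfying $(*)$. Then $Z^\infty$ is a group for every pointlike $Z\subseteq N$. Consequently, every pointlike set of idempotents is a singleton, and $W_N(\{e\})=H_e$.*

*Proof.* Let $\mathcal F$ be the family of nonempty subsets of products $x_0H_{e_1}x_1\cdots H_{e_m}x_m$, where $m\geq0$ and $x_i\in N$. It contains the singletons and is closed under nonempty subsets and products.

Let $Z$ be a nonempty subset of such a product, and put $z_0=x_0e_1x_1\cdots e_mx_m$. Any $z\in Z^n$ can be transformed into $z_0^n$ by replacing, one at a time, factors $h=h^{\omega+1}\in H_{e_i}$ by $e_i=h^\omega$. By $(*)$, no such replacement changes the $\omega$-power of the product. Thus $z^\omega=z_0^\omega$.

It follows that $Z^+$ has exactly one idempotent. This idempotent lies in the minimal ideal of $Z^+$, which therefore equals $Z^\infty$. A finite simple semigroup with one idempotent is a group. So $Z^\infty$ is a group, and in particular $Z^\infty\in\mathcal F$. By Henckell's theorem, every pointlike set lies in $\mathcal F$. This proves the first assertion.

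A pointlike set $D$ of idempotents is contained in the group $D^\infty$, so it is a singleton. If $z\in W_N(\{e\})$, then $z=eze$ lies in the group $\{e,z\}^\infty$, whose identity is $e$. Conversely, if $h\in H_e$, then $\{e,h\}\subseteq\{h\}^\infty$ is pointlike. ∎

A **group pattern** is a sequence of fewer than $2|M|^2$ items, each either a letter or a pair $(h,h')$ of elements of one maximal subgroup of $M$. Its value $(s,s')\in M^2$ is defined as before. Its languages $K$ and $K'$ are obtained by keeping the letters, replacing each pair $(h,h')$ by $\varphi^{-1}(h)$ and $\varphi^{-1}(h')$ respectively, and concatenating.

**Theorem 9.** *The monoid $M$ belongs to $\mathbf A\vee\mathbf H$ if and only if it satisfies $(*)$ and every group pattern with $\mathbf H$-inseparable languages has $s=s'$.*

*Proof.* We may assume that $M$ satisfies $(*)$. Then so does every cover $M_\gamma\subseteq M\times G$.

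The set $\rho^{-1}(H_e)$ is a subsemigroup of the finite group $H_e\times G$, so it is a group. It contains every subgroup with identity $\tilde e$, and is therefore the maximal one. By Lemma 8,
$$W_{M_\gamma}(\{\tilde e\})=\{(h,g):\ h\in H_e,\ g\in\gamma(\varphi^{-1}(h))\}.$$
Thus the only sets $D$ are the singletons $\{e\}$, and (4) remains true with $\varphi^{-1}(h)$ in place of $R(h,\{e\})$.

The proofs of Theorem 6 and Corollary 7 use the languages $R(s,D)$ only through (4). So the $(\mathbf A\vee\mathbf H)$-pointlike pairs are exactly the values of group patterns with $\mathbf H$-inseparable languages. ∎

**Proof of the upper bound in Theorem A.** Take $\Sigma=M$. The pseudoidentity $(*)$ can be checked in polynomial time. If it holds, Theorem 9 shows that non-membership is certified by a group pattern with $s\ne s'$ and $\mathbf G$-inseparable languages. These languages have automata with $O(|M|^3)$ states. By the group separation theorem, the certificate can be checked in polynomial time. Hence membership is in coNP. ∎

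**Proof of Theorem B.** The listed pseudoidentities hold in both $\mathbf A$ and $\mathbf H$. Conversely, let $M$ satisfy them, and consider a group pattern with $\mathbf H$-inseparable languages
$$K=w_0\varphi^{-1}(h_1)w_1\cdots\varphi^{-1}(h_m)w_m,\qquad K'=w_0\varphi^{-1}(h'_1)w_1\cdots\varphi^{-1}(h'_m)w_m,$$
where the $w_j$ are words. By Theorem 9, it suffices to show that $s=s'$.

In $\Pi$, the closure of a product is the product of the closures. So there are $u_j,u'_j\in\Pi$ with $\varphi(u_j)=h_j$ and $\varphi(u'_j)=h'_j$ such that
$$w_0u_1w_1\cdots u_mw_m=_{\mathbf H}w_0u'_1w_1\cdots u'_mw_m. \tag{5}$$
Put $x_0=w_0$, and for $j\ge1$ put $x_j=u'_jw_j$ and $y_j=u_j(u'_j)^{\omega-1}$.

In every finite group, $y_j^{\omega+1}u'_j=u_j$ and $y_j^\omega u'_j=u'_j$. These equalities also hold after applying $\varphi$, because $h_j$ and $h'_j$ lie in one subgroup. So the corresponding instance of $(**)$ holds in $\mathbf H$ by (5), and $\varphi$ maps its two sides to $s$ and $s'$. Hence $s=s'$.

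Now let $\mathbf H=\mathbf G$, and let $F$ be the free group on $\Sigma$. It remains to choose the $u_j,u'_j$ as $\kappa$-terms for which (5) holds in $F$.

For an idempotent $e$, let $\Lambda_e\le F$ be the subgroup generated by $\varphi^{-1}(e)$. It is a rational subset of $F$, so it is finitely generated by the Anisimov–Seifert theorem [5]. For $h\in H_e$, fix $v_h\in\varphi^{-1}(h)$. Then $\varphi^{-1}(h)\subseteq v_h\Lambda_e$, because $\varphi(w)=h$ implies
$$v_h^{-1}w=(v_{h^{-1}}v_h)^{-1}(v_{h^{-1}}w)\in\Lambda_e.$$
Reading inverses of words in $\varphi^{-1}(e)$ as $(\omega-1)$-powers, we see that each element of $v_h\Lambda_e$ is represented by a $\kappa$-term with $\varphi$-value $h$.

In the expressions for $K$ and $K'$, replace each $\varphi^{-1}(h)$ by the corresponding coset. This gives sets $C\supseteq K$ and $C'\supseteq K'$ in $F$. Since $K$ and $K'$ are $\mathbf G$-inseparable, (RZ) shows that $C\cap C'\ne\emptyset$. A common element provides the required terms. This passage to cosets follows the method of Pin and Reutenauer [12]. ∎

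## 6. Hardness

We finish the proof of Theorem A by a reduction from unsatisfiability. The idea is that an equation in the free group can force a word to be periodic, and so force every clause to use the same assignment.

### The construction

Let $\Phi$ be a formula in conjunctive normal form with $r\ge1$ variables and $n$ nonempty clauses. By repeating clauses, we may assume $n\ge3$. Put $q=r+1$ and $\Sigma_0=\{a_0,\dots,a_q\}$.

Encode an assignment $\nu$ by the word
$$b_\nu=a_0^{c_0}a_1^{c_1}\cdots a_q^{c_q}.$$
Here $c_0=c_q=1$. For $1\le i\le r$, we take $c_i=2$ if variable $i$ is true and $c_i=1$ otherwise. Define
$$Y=\{b_{\nu_1}\cdots b_{\nu_n}:\ \nu_j\text{ satisfies clause }j\text{ for each }j\},\qquad U=a_0^+a_1^+\cdots a_q^+.$$

Build a nondeterministic automaton for $UYU$ in three parts.

1. The first part has initial state $\iota$ and further states $p_0,\dots,p_q$. Its transitions are $\iota\xrightarrow{a_0}p_0$, the transitions $p_{i-1}\xrightarrow{a_i}p_i$, and a loop labelled $a_i$ at each $p_i$.
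2. The second part is acyclic and reads $Y$ from $p_q$ to a state $\iota'$. It remembers the clause number, the position within the assignment, and whether the current clause has been satisfied. It has $O(nr)$ states.
3. The third part is a copy of the first, with states $\iota',p'_0,\dots,p'_q$. The only final state is $p'_q$.

To obtain a *monoid* of polynomial size, we write the states into the word. Let $S$ be the state set, put $\Sigma=\Sigma_0\sqcup S$, and let $\eta:\Sigma^*\to\Sigma_0^*$ erase the states. Let $B$ consist of the words
$$s_0^{m_0}\,t_1\,s_1^{m_1}\cdots t_l\,s_l^{m_l}\qquad(\text{all }m_i\ge1)$$
such that $s_0\xrightarrow{t_1}s_1\cdots\xrightarrow{t_l}s_l$ is an accepting run.

A word lies in $B$ exactly when it begins with $\iota$, ends with $p'_q$, and avoids the following factors:

* two consecutive letters of $\Sigma_0$;
* two consecutive distinct states;
* a factor $sts'\in S\Sigma_0S$ that is not a transition.

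In particular, $B$ is star-free.

Let $L$ be the set of words $x\in B$ in which the factor $a_0p_0$ occurs an even number of times. For $x\in B$, this number is the length of the initial run of $a_0$'s in $\eta(x)$.

The syntactic monoid of $L$ is computable in polynomial time. To see this, put all words containing a forbidden factor in one class, and put each word of length at most one in its own class. Classify the remaining words by their first two letters, their last two letters, and the parity of their number of factors $a_0p_0$. This is a congruence recognizing $L$, with at most $2|\Sigma|^4+|\Sigma|+2$ classes. Products of classes are computed directly from these data. The syntactic quotient can then be found in polynomial time.

It remains to prove the following.

**Proposition 10.** *The syntactic monoid of $L$ lies in $\mathbf A\vee\mathbf G$ if and only if $\Phi$ is unsatisfiable.*

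### The satisfiable case

Let $\nu$ satisfy $\Phi$. Write $b=b_\nu$, with exponent vector $\mathbf c$, and put $w=b^n\in Y$.

Suppose that the syntactic monoid lies in $\mathbf A\vee\mathbf G$. Then $L$ is recognized by a morphism $(\alpha,\gamma):\Sigma^*\to T\times G$, with $T$ finite aperiodic and $G$ a finite group. Choose an even $\ell\ge2$ such that $t^\ell=t^{\ell+1}$ for all $t\in T$ and $g^\ell=1$ for all $g\in G$.

Fix a path labelled $w$ from $p_q$ to $\iota'$. Form $\hat w$ by following each letter of $w$ with $\ell$ copies of the state reached. For $\mathbf d,\mathbf d'\in\mathbb N^{q+1}$, put
$$x(\mathbf d,\mathbf d')=\iota^\ell\prod_{i=0}^q\bigl(a_ip_i^{\ell}\bigr)^{\ell+d_i}\cdot\hat w\cdot\prod_{i=0}^q\bigl(a_i(p'_i)^{\ell}\bigr)^{\ell+d'_i}\ \in B.$$
All these words have the same image under $\alpha$. Also,
$$\gamma(x(\mathbf c,\mathbf 0))=\gamma(bw)=\gamma(wb)=\gamma(x(\mathbf 0,\mathbf c)).$$
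But $\ell$ is even and $c_0=1$, so $x(\mathbf 0,\mathbf c)\in L$ and $x(\mathbf c,\mathbf 0)\notin L$. This is a contradiction.

### The unsatisfiable case

In the free group on $\Sigma_0$, put
$$E=\langle a_0\rangle\langle a_1\rangle\cdots\langle a_q\rangle,\qquad E_0=\langle a_0^2\rangle\langle a_1\rangle\cdots\langle a_q\rangle,\qquad E_1=a_0E_0.$$
The sets $E_0$ and $E_1$ are disjoint subsets of $E$, since they differ in the parity of the exponent sum of $a_0$.

**Claim.** *Suppose that $\Phi$ is unsatisfiable. If $w\in Y$ and $uwv=u'wv'$ with $u,u',v,v'\in E$, then $u=u'$.*

A *syllable* of a reduced word is a maximal factor that is a power of one letter. Write
$$w=b_{\nu_1}\cdots b_{\nu_n}=a_0w^\circ a_q.$$
The word $w^\circ$ has syllables $\sigma_1,\dots,\sigma_N$, where $N=n(q+1)-2>q+2$. The syllable $\sigma_i$ is a power of $a_{i\bmod(q+1)}$. In particular, $w^\circ$ begins with $a_1$ and ends with $a_r$.

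The reduced form of $ua_0$ has at most $q+2$ syllables, and it is empty or ends with $a_0^{\pm1}$. The reduced form of $a_qv$ is empty or begins with $a_q^{\pm1}$. So the syllable sequence of $uwv$ is the concatenation of those of $ua_0$, $w^\circ$ and $a_qv$. The same holds for $u'wv'$.

Let $\delta\le q+2$ be the absolute difference between the numbers of syllables of $ua_0$ and $u'a_0$. If $\delta=0$, uniqueness of reduced forms gives $u=u'$.

If $\delta>0$, comparing the two occurrences of $w^\circ$ gives
$$\sigma_i=\sigma_{i+\delta}\qquad(1\le i\le N-\delta).$$
Taking $i=1$ shows that $q+1$ divides $\delta$, so $\delta=q+1$. Every syllable that encodes a variable lies in $w^\circ$. Hence $\nu_1=\cdots=\nu_n$, and this assignment satisfies $\Phi$. This contradiction proves the claim.

By the claim, $E_0wE$ and $E_1wE$ are disjoint for every $w\in Y$. By (RZ), they have disjoint images under some morphism $\gamma_w$ to a finite group.

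Put $B_w=B\cap\eta^{-1}(UwU)$. This language is star-free, because star-free languages are closed under concatenation, intersection and inverse morphisms. Moreover, $B=\bigcup_{w\in Y}B_w$.

For $x\in B_w$, the word $\eta(x)$ lies in $E_0wE$ if $x\in L$, and in $E_1wE$ otherwise. Therefore
$$L=\bigcup_{w\in Y}\Bigl(B_w\cap(\gamma_w\circ\eta)^{-1}\bigl(\gamma_w(E_0wE)\bigr)\Bigr).$$
Since $Y$ is finite, $L$ is a Boolean combination of star-free languages and group languages. Its syntactic monoid therefore lies in $\mathbf A\vee\mathbf G$. This proves Proposition 10 and completes the proof of Theorem A. ∎
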